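\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\md}[1]{\ (\mathrm{mod}\ #1)}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Twisted $GL_3$ $L$-functions in the depth aspect]{The exponent $3/5$ for twisted $GL_3$ $L$-functions in the depth aspect, uniformly in the prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be any Hecke--Maass cusp form for $SL_3(\Z)$. For primitive characters $\chi$ modulo $q=p^\kappa$ with $\kappa\ge4$ we show that
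$$
L\left(\tfrac12,\pi\otimes\chi\right)\ll_{\pi,\eps}p^{\frac12\lceil 6\kappa/5\rceil}q^{\eps}\le p^{2/5}q^{3/4-3/20+\eps}.
$$
This doubles the saving in the bound $p^{3/4}q^{3/4-3/40+\eps}$ of Sun and Zhao, and it is subconvex, uniformly in $p$, for every $\kappa\ge4$. The result extends to products of such prime powers. The proof expresses the twisted sum of Fourier coefficients as a period over the Heisenberg group, replaces the cusp form by a truncated Whittaker vector, and counts pairs of orthogonal integer vectors.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subconvexity problem asks for a bound for an $L$-function on the critical line that is smaller, by a power, than the fourth root of its analytic conductor. Let $\pi$ be a fixed Hecke--Maass cusp form for $SL_3(\Z)$, not assumed to be self-dual. In the $t$-aspect the convexity exponent for $L(1/2+it,\pi)$ is $3/4$. It was lowered to $11/16$ by Munshi \cite{MuIII}, to $27/40$ by Aggarwal \cite{Ag}, and to $5/8$ by Aggarwal, Leung and Munshi \cite{ALM}.

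For the twist by a primitive character $\chi$ of conductor $q$, convexity gives $L(1/2,\pi\otimes\chi)\ll q^{3/4+\eps}$. Munshi obtained power savings for suitably factorable $q$ in \cite{MuII} and for prime $q$ in \cite{MuIV}. For prime $q$, Holowinsky and Nelson \cite{HoN} reached the exponent $3/4-1/36$. More is known in the depth aspect $q=p^\kappa$. There Blomer and Mili\'cevi\'c \cite{BM} proved the Weyl bound for twists of $GL_2$ forms, and Sun and Zhao \cite{SZ} proved that for $\kappa\ge3$
\begin{equation}\label{SZbound}
L\left(\tfrac12,\pi\otimes\chi\right)\ll_{\pi,\eps}p^{3/4}q^{3/4-3/40+\eps}.
\end{equation}
The exponent $27/40$ of \eqref{SZbound} also appears in the hybrid bound of Wang and Zhu \cite{WZ}, and in the work of Lin and Michel \cite{LM} on moduli with a prime factor near $q^{2/5}$. For symmetric square lifts, Munshi \cite{MuS} obtained the exponent $2/3$ in the depth aspect. We prove the following.

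\begin{theorem}\label{main}
Let $\pi$ be a Hecke--Maass cusp form for $SL_3(\Z)$ and let $\eps>0$. If $\chi$ is primitive modulo $q=p^\kappa$, where $p$ is any prime and $\kappa\ge4$, then
$$
L\left(\tfrac12,\pi\otimes\chi\right)\ll_{\pi,\eps}p^{\frac12\lceil6\kappa/5\rceil}q^\eps\le p^{2/5}q^{3/5+\eps}.
$$
More generally, if $\chi$ is primitive modulo $q$ and $p^4\mid q$ for every prime $p\mid q$, then
$$
L\left(\tfrac12,\pi\otimes\chi\right)\ll_{\pi,\eps}q^\eps\prod_{p^\kappa\|q}p^{\frac12\lceil6\kappa/5\rceil}.
$$
\end{theorem}

\begin{remark}
The implied constants do not depend on the primes dividing $q$. When $p$ varies, \eqref{SZbound} is subconvex only for $\kappa>10$. Theorem \ref{main} gives $q^{2/3+\eps}$ for all $\kappa\ge4$, and $q^{9/14+\eps}$ if also $\kappa\ne6$. It gives $q^{5/8+\eps}$ whenever $q$ is a fourth power and $q^{3/5+\eps}$ whenever $q$ is a fifth power. Together with convexity for $\kappa\le3$, it shows that $p^{9/20}q^{3/5+\eps}$ is a valid bound for every prime power. Thus both exponents in \eqref{SZbound} are lowered throughout its range.
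\end{remark}

\begin{remark}
The natural goal is the Weyl bound $q^{1/2+\eps}$, and we do not reach it. The end of Section 2 indicates what is missing.
\end{remark}

\begin{remark}
The circle method is not used, but several ideas come from earlier work. The period in Lemma \ref{period} is a Fourier--Jacobi form of the zeta integral of Jacquet, Piatetski-Shapiro and Shalika \cite{JPSS}. Averaging a vector over a group that preserves the period, before applying Cauchy--Schwarz, is a device of Venkatesh \cite{Ve}. Here it plays the part of Munshi's conductor lowering \cite{MuII}. The resulting vectors are variants of Howe vectors (see \cite{Ba}). Bounding periods of such microlocalized vectors by counting matrices is the strategy of Nelson \cite{Ne}, Marshall \cite{Ma} and Hu and Nelson \cite{HuN} in general rank. Character sums like those of Lemma \ref{charsum} occur in Heath-Brown \cite{HB}.
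\end{remark}

\medskip
\noindent{\bf Notation.}
We write $e(x)=e^{2\pi ix}$, and $\tau(n)$ for the number of divisors of $n$. The value of $\eps$ may change from line to line, and implied constants may depend on $\pi$ and $\eps$. A bar over a residue class denotes its inverse. We identify $SL_3(\R)$ with $PGL_3(\R)$, and $U$ is the group of matrices
$$
u(x,y,z)=\begin{pmatrix}1&x&z\\0&1&y\\0&0&1\end{pmatrix}.
$$
The quotient $[U]=U(\Z)\backslash U(\R)$ has the fundamental domain $0\le x,y,z<1$ and the measure $dx\,dy\,dz$. Finally, $\pi^\infty$ is the space of smooth vectors in the subrepresentation of $L^2(SL_3(\Z)\backslash SL_3(\R))$ generated by $\pi$.

\section{Sketch of the proof}

Suppose that $q=R^5$, and consider $\mathscr S(N)=\sum_{n\sim N}A_\pi(1,n)\chi(n)$ with $N=q^{3/2}$. The $q$-th Fourier coefficient of a vector $\phi\in\pi^\infty$ along the centre of $U$ contains the additive twists of $A_\pi(1,n)$ modulo $q$. Pairing it with a theta function made from $\chi$ gives
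$$
\frac{\mathscr S(N)}{\sqrt N}\approx q\int_{[U]}\phi(u\mathbf a)\,\theta(u)\,du,\qquad \mathbf a=\diag(q^{-1/2},1,q^{1/2}),
$$
where $\theta$ has mean square $1$. The closed orbit $[U]\mathbf a$ has volume $q^2$.

Split $\theta$ into about $R$ pieces according to residue classes modulo $R$. Each piece transforms by a nondegenerate character under the lattice of all $u(x,y,z)$ with $x,y\in R^{-1}\Z$ and $z\in R^{-3}\Z$. We may therefore average $\phi$ against this character, which divides its mean square by $R^5$. The absolute value of the new vector is invariant under a $p$-adic group of volume about $R^{-6}$. The $R$ vectors that arise are translates of each other, so one application of Cauchy--Schwarz treats all the pieces together. We obtain
$$
\frac{|\mathscr S(N)|^2}{N}\ll R^6\int_{[U]}|\theta(u)|^2\,\mathscr N(u)\,du,
$$
where $\mathscr N(u)$ counts the self-intersections of the thickened orbits.

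These self-intersections correspond to pairs of orthogonal integer vectors subject to congruences. The expected number is $1+q^2/R^{10}$, and Poisson summation confirms this on average against $|\theta|^2$. Hence
$$
\frac{|\mathscr S(N)|^2}{N}\ll R^6+\frac{q^2}{R^4}\ll q^{6/5}.
$$
For the Weyl bound one would take $R=q^{1/6}$, and one would then need to save a further factor $R^2$ in the second term. That requires cancellation among the self-intersections, which we count with absolute values.

\section{Proof of Theorem 1}

We treat the general modulus in Theorem \ref{main}. Fix a nonzero smooth function $V\ge0$ with $V(1/y)=yV(y)$, supported in a neighbourhood of $1$ that is small enough in terms of $\pi$ (see Section 4). Put
$$
\mathscr S(N)=\sum_{n\ge1}A_\pi(1,n)\chi(n)V\left(\frac nN\right).
$$
The Rankin--Selberg estimate gives $\mathscr S(N)\ll N$. The Mellin transform of $V$ satisfies $\widetilde V(s)=\widetilde V(1-s)$ and $\widetilde V(1/2)>0$, and
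$$
\int_0^\infty\mathscr S(N)N^{-s}\frac{dN}N=\widetilde V(s)L(s,\pi\otimes\chi)\qquad(\mathrm{Re}\,s>1).
$$
We use the approximate functional equation \cite[Theorem 5.3]{IK} with the even test function $e^{s^2}\widetilde V(1/2+s)/\widetilde V(1/2)$. It expresses $L(1/2,\pi\otimes\chi)$ through the integrals of $\mathscr S(N)N^{-3/2}$ and of its complex conjugate against weights that are $O_j((1+N/q^{3/2})^{-j})$ for every $j$. Therefore
\begin{equation}\label{afe}
L\left(\tfrac12,\pi\otimes\chi\right)\ll q^\eps\Big(1+\sup_{N\le q^{3/2+\eps}}\frac{|\mathscr S(N)|}{\sqrt N}\Big).
\end{equation}

Define
$$
R=\prod_{p^\kappa\|q}p^{\lfloor(\kappa+2)/5\rfloor},\qquad C=\prod_{p^\kappa\|q}p^{\lfloor4\kappa/5\rfloor},\qquad H=\frac CR,\qquad B=\mathrm{lcm}\Big(R^2,\frac HR\Big),
$$
and let $Q$ be the least positive integer with $qR\mid Q^2$. The exponents of $p$ in these numbers are as follows. Since $\kappa\ge4$, we have $k\ge1$ except in the last column.
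$$
\begin{array}{c|ccccc}
q&5k&5k+1&5k+2&5k+3&5k+4\\ \hline
R&k&k&k&k+1&k+1\\
H&3k&3k&3k+1&3k+1&3k+2\\
B&2k&2k&2k+1&2k+2&2k+2\\
C&4k&4k&4k+1&4k+2&4k+3\\
Q&3k&3k+1&3k+1&3k+2&3k+3\\
q^2/C&6k&6k+2&6k+3&6k+4&6k+5
\end{array}
$$
In particular $R$ and $q$ have the same prime factors, and
\begin{equation}\label{div}
R^3\mid q,\quad R^2\mid B\mid H\mid q,\quad H\mid BR,\quad C\mid B^2,\quad q^{1/2}\le H,\quad Q\le q^{1/2}R.
\end{equation}

\begin{proposition}\label{prop}
For $N\le q^{3/2+\eps}$ we have
$$
|\mathscr S(N)|^2\ll Nq^\eps\Big(BC+\frac{q^2}C+qR+\frac{BCQ}{R^3}\Big).
$$
\end{proposition}

By the table, each of the four terms is at most $q^2/C=\prod p^{\lceil6\kappa/5\rceil}$. So Theorem \ref{main} is a consequence of \eqref{afe} and Proposition \ref{prop}.

The rest of this section proves the proposition. Put $M=N/q$. In view of the bound $\mathscr S(N)\ll N$, we may assume that
\begin{equation}\label{range}
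\max(R,q/C)\le M\le q^{1/2+\eps}.
\end{equation}

\subsection{A period over the Heisenberg group}

Throughout, $\xi$ and $\xi'$ run over the reduced residue classes modulo $R$. For $\Phi\in C_c^\infty(\R)$ let
$$
\Theta_\xi(u(x,y,z))=e(-qz)\sum_{d\equiv\xi\md R}\chi(d)e(-dy)\Phi\Big(\frac{d+qx}M\Big).
$$
Since $R^2\mid H$, the set
$$
\Lambda=\{u(x,y,z):x,y\in R^{-1}\Z,\ z\in H^{-1}\Z\}
$$
is a group, and it contains $U(\Z)$ with index $R^2H$. Since $R^2\mid q$ and $\chi$ is primitive, there is an integer $\alpha$ coprime to $R$ such that $\chi(1+qx)=e(\alpha x)$ for $x\in R^{-1}\Z$. Define characters of $\Lambda$ by
$$
\psi_\xi(u(x,y,z))=e(\alpha\overline\xi x+\xi y).
$$
Let $n=u(x_0,y_0,z_0)\in\Lambda$. Then $nu(x,y,z)=u(x_0+x,y_0+y,z_0+z+x_0y)$, and $qx_0$ is a multiple of $R$. The substitution $d\mapsto d-qx_0$ gives
\begin{equation}\label{equi}
\Theta_\xi(nu)=\overline{\psi_\xi(n)}\,\Theta_\xi(u).
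\end{equation}
In particular $\Theta_\xi$ is a function on $[U]$. For $\phi\in\pi^\infty$ put
$$
\mathscr I(\phi,\Phi)=\sum_\xi\int_{[U]}\phi(u\mathbf a)\Theta_\xi(u)\,du,\qquad\mathbf a=\diag(q^{-1},M^{-1},1).
$$

\begin{lemma}\label{period}
There are finitely many pairs $(\phi_i,\Phi_i)\in\pi^\infty\times C_c^\infty(\R)$, depending only on $\pi$ and $V$, such that
$$
|\mathscr S(N)|=q^{3/2}\Big|\sum_i\mathscr I(\phi_i,\Phi_i)\Big|.
$$
They can be chosen so that $\phi_i(g)=\int f_i(h)\phi_i'(gh)\,dh$ with $f_i\in C_c^\infty(SL_3(\R))$ and $\phi_i'\in\pi^\infty$.
\end{lemma}

The proof is in Section 4. From now on we fix $i$, drop it from the notation, and write $\mathscr I=\mathscr I(\phi,\Phi)$. Let $\Omega$ be the support of $f$.

\subsection{Conductor lowering and Cauchy--Schwarz}

Let $G_{\rm f}$ be the group of finite-adelic $3\times3$ matrices with determinant in $\Zh^\times$. We give it the Haar measure for which $GL_3(\Zh)$ has volume $1$. Let $\Gamma=SL_3(\Q)$ and $\mathbb X=\Gamma\backslash(SL_3(\R)\times G_{\rm f})$. As $G_{\rm f}=\Gamma\cdot GL_3(\Zh)$, the elements of $\pi^\infty$ are right $GL_3(\Zh)$-invariant functions on $\mathbb X$.

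Let $\widehat\Lambda=\prod_p\Lambda_p$ be the closure of $\Lambda$ in $G_{\rm f}$. The characters $\psi_\xi$ extend to it by continuity. Using the probability Haar measure on $\widehat\Lambda$, put
$$
\phi^\flat(g)=\int_{\widehat\Lambda}\phi(gn)\psi_1(n)\,dn.
$$
For $p\mid q$ let $\mathcal B_p$ be the set of lower triangular $\beta\in GL_3(\Z_p)$ such that, in $\Z_p$,
\begin{equation}\label{Bp}
\begin{gathered}
\beta_{11}\equiv\beta_{22}\equiv\beta_{33}\md R,\qquad\beta_{21}\equiv\beta_{32}\equiv0\md B,\\
\beta_{31}\equiv0\md C,\qquad\beta_{21}\equiv\alpha\beta_{32}\md H.
\end{gathered}
\end{equation}
Set $J=\prod_{p\mid q}\Lambda_p\mathcal B_p\times\prod_{p\nmid q}GL_3(\Z_p)$.

\begin{lemma}\label{vector}
The set $J$ is a compact open subgroup of $G_{\rm f}$, and $\vol(J)\gg q^{-\eps}(BC)^{-1}$. For every $\phi\in\pi^\infty$ the function $|\phi^\flat|$ is right $J$-invariant, and
$$
\|\phi^\flat\|^2_{L^2(\mathbb X)}\ll q^\eps(R^2H)^{-1}\|\phi\|^2_{L^2(\mathbb X)}.
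$$
\end{lemma}

This is proved in Section 5. Lift each $\xi$ to $\Zh^\times$ and let $t_\xi=\diag(1,\xi,1)\in GL_3(\Zh)$. Then $t_\xi$ normalizes $\widehat\Lambda$, and $\psi_\xi(n)=\psi_1(t_\xi nt_\xi^{-1})$. For $n\in\Lambda$ we have $\phi(nu\mathbf a,1)=\phi(u\mathbf a,n^{-1})$. Hence
$$
\frac1{R^2H}\sum_{n\in U(\Z)\backslash\Lambda}\phi(nu\mathbf a)\overline{\psi_\xi(n)}=\phi^\flat(g_{u,\xi}),\qquad g_{u,\xi}=(u\mathbf a,t_\xi^{-1}).
$$
Together with \eqref{equi}, this yields
$$
\mathscr I=\sum_\xi\int_{[U]}\phi^\flat(g_{u,\xi})\Theta_\xi(u)\,du.
$$

Define functions on $\mathbb X$ by $k_{u,\xi}(g)=\sum_{\gamma\in\Gamma}\mathbf 1_{\Omega\times J}(g_{u,\xi}^{-1}\gamma g)$. By the last assertion of Lemma \ref{period} and the $J$-invariance in Lemma \ref{vector},
$$
|\phi^\flat(g_{u,\xi})|\ll\vol(J)^{-1}\big\langle|(\phi')^\flat|,k_{u,\xi}\big\rangle.
$$
We insert this and apply Cauchy--Schwarz in $L^2(\mathbb X)$. We then use the inequality $2|\Theta_\xi(u)\Theta_{\xi'}(u')|\le|\Theta_\xi(u)|^2+|\Theta_{\xi'}(u')|^2$. The result is
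\begin{equation}\label{cs}
|\mathscr I|^2\ll\frac{q^\eps}{R^2H\vol(J)^2}\sum_\xi\int_{[U]}|\Theta_\xi(u)|^2\sum_{\xi'}\int_{[U]}\langle k_{u,\xi},k_{u',\xi'}\rangle\,du'\,du.
\end{equation}
Let $\Gamma_{\xi',\xi}=\Gamma\cap t_{\xi'}^{-1}Jt_\xi$. This set is stable under left multiplication by $\Lambda$, and unfolding gives
$$
\langle k_{u,\xi},k_{u',\xi'}\rangle\ll\vol(J)\,\#\{\gamma\in\Gamma_{\xi',\xi}:\mathbf a^{-1}u'^{-1}\gamma u\mathbf a\in\Omega\Omega^{-1}\}.
$$
Now unfold the integral over $u'$ to $U(\R)$. The index of $U(\Z)$ in $\Lambda$ is $R^2H$, and the map $n\mapsto\mathbf an\mathbf a^{-1}$ multiplies volumes in $U(\R)$ by $q^{-2}$. So
\begin{equation}\label{unfold}
\int_{[U]}\langle k_{u,\xi},k_{u',\xi'}\rangle\,du'\ll\frac{R^2H\vol(J)}{q^2}\,\#\{\gamma\in\Lambda\backslash\Gamma_{\xi',\xi}:\mathbf a^{-1}\gamma u\mathbf a\in U(\R)\Omega\Omega^{-1}\}.
\end{equation}

For $\gamma\in\Gamma_{\xi',\xi}$ let $v=(v_1,v_2,v_3)$ be its last row, and let $w=(w_1,w_2,w_3)^T$ be the first column of $\gamma^{-1}$. At a prime $p\mid q$ we have $\gamma=nt_{\xi'}^{-1}\beta t_\xi$ with $n\in\Lambda_p$ and $\beta\in\mathcal B_p$. Thus
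$$
v=(\beta_{31},\xi\beta_{32},\beta_{33}),\qquad
w^T=\Big(\frac1{\beta_{11}},\ -\frac{\beta_{21}}{\xi\beta_{11}\beta_{22}},\ \frac{\beta_{21}\beta_{32}-\beta_{22}\beta_{31}}{\det\beta}\Big).
$$
It follows from \eqref{div} and \eqref{Bp} that $v$ and $w$ are primitive integer vectors with
\begin{equation}\label{cong}
\begin{gathered}
v_1w_1+v_2w_2+v_3w_3=0,\qquad C\mid v_1,w_3,\qquad B\mid v_2,w_2,\\
v_3w_1\equiv1\md R,\qquad\alpha v_2+\xi^2v_3^2w_2\equiv0\md H.
\end{gathered}
\end{equation}
The pair $(v,w)$ determines the coset $U(\Q)\gamma$. A factorization as an element of $U$ times a lower triangular matrix is unique. So, for given $\xi$, the pair $(v,w)$ determines both $\xi'$ and $\Lambda\gamma$.

The archimedean condition in \eqref{unfold} implies that the last row of $\mathbf a^{-1}\gamma u\mathbf a$ and the first column of its inverse are bounded. Write $u=u(x,y,z)$, $vu=(v_1,X,Z)$ and $u^{-1}w=(Z',Y,w_3)^T$, so that
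$$
\begin{gathered}
X=v_1x+v_2,\qquad Y=w_2-w_3y,\\
Z=v_1z+v_2y+v_3,\qquad Z'=w_1-w_2x+w_3(xy-z).
\end{gathered}
$$
Then, with a constant $c$ depending only on $\Omega$,
\begin{equation}\label{size}
|v_1|,|w_3|\le cq,\qquad|X|\le cM,\qquad|Y|\le cq/M,\qquad|Z|,|Z'|\le c.
\end{equation}
Let $\mathscr N_\xi(u)$ be the number of pairs of primitive vectors satisfying \eqref{cong} and \eqref{size}. By \eqref{cs}, \eqref{unfold} and Lemma \ref{vector},
\begin{equation}\label{IT}
|\mathscr I|^2\ll q^{-2+\eps}BC\,\mathscr T,\qquad\mathscr T=\sum_\xi\int_{[U]}|\Theta_\xi(u)|^2\mathscr N_\xi(u)\,du.
\end{equation}
We write $\mathscr T=\mathscr T_1+\mathscr T_0$, where $\mathscr T_1$ comes from the pairs with $v_1w_3\ne0$.

\subsection{Poisson summation}

The function $F_\xi(x,y)=|\Theta_\xi(u(x,y,z))|^2$ has period $1$ in both variables. When the square is opened, the diagonal terms give
\begin{equation}\label{ymean}
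\int_0^1F_\xi(x,y)\,dy\le\sum_{d\equiv\xi\md R}\Big|\Phi\Big(\frac{d+qx}M\Big)\Big|^2\ll\frac MR,
\end{equation}
because $M\ge R$. By Poisson summation modulo $q$, the remaining terms add up to
\begin{equation}\label{four}
\frac Mq\sum_{\substack{m\ne0\\R\mid m}}\sum_{n\in\Z}\mathfrak C_\xi(m,n)\mathfrak I(m,n)e(nx-my),
\end{equation}
where
\begin{align*}
\mathfrak C_\xi(m,n)&=\sum_{\substack{d\md q\\d\equiv\xi\md R}}\chi(d+m)\overline\chi(d)e\Big(\frac{nd}q\Big),\\
\mathfrak I(m,n)&=\int_\R\Phi\Big(s+\frac mM\Big)\overline{\Phi(s)}e\Big(-\frac{nMs}q\Big)ds.
\end{align*}
The integral vanishes unless $m\ll M$, and it is $O((1+|n|M/q)^{-2})$. The next lemma is proved in Section 6.

\begin{lemma}\label{charsum}
Let $R\mid m$. Then $\mathfrak C_\xi(m,n)=0$ unless $R\mid n$, and
$$
\sum_\xi|\mathfrak C_\xi(m,n)|\ll q^\eps Q\,(m/R,q).
$$
\end{lemma}

Let $n_1\le cq/C$ and $n_2$ be positive integers coprime to $q$. Averaging \eqref{four} over a grid of size $n_1\times n_2$ retains only the terms with $n_1\mid n$ and $n_2\mid m$. Let $\mathscr E_\xi(n_1,n_2)$ be the sum of the absolute values of these terms, including the factor $M/q$. Then, uniformly in $x$ and $y$,
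\begin{equation}\label{grid}
\frac1{n_1n_2}\sum_{i\md{n_1}}\ \sum_{j\md{n_2}}F_\xi\Big(x+\frac i{n_1},y+\frac j{n_2}\Big)\ll\frac MR+\mathscr E_\xi(n_1,n_2).
\end{equation}
We have $\sum_{1\le l\le T}(l,q)\le T\tau(q)$ for all $T>0$. Also $MRn_1/q\ll M/H\le q^\eps$ by \eqref{div} and \eqref{range}. Lemma \ref{charsum} therefore gives
\begin{equation}\label{E}
\sum_\xi\mathscr E_\xi(n_1,n_2)\ll q^\eps\,\frac{MQ}q\cdot\frac M{Rn_2}\Big(1+\frac q{MRn_1}\Big)\ll q^\eps\frac{MQ}{R^2n_1n_2}.
\end{equation}
In the same way, keeping only $n=0$ in \eqref{four} and using $Q\le q^{1/2}R$,
\begin{equation}\label{xmean}
\sum_\xi\sup_y\int_0^1F_\xi(x,y)\,dx\ll M+q^\eps\frac{M^2Q}{qR}\ll q^\eps M.
\end{equation}

We shall also use the following identity several times. If $l\ne0$ is a multiple of a positive integer $h$, then for all real $t$ and all $T>0$,
\begin{equation}\label{tile}
\sum_{j\in\Z}\mathrm{meas}\{z\in[0,1]:|lz+hj+t|\le T\}=\frac{2T}h.
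\end{equation}

\subsection{The pairs with $v_1w_3\ne0$}

By \eqref{div}, the numbers $P=C/B$ and $E=B^2/C$ are integers. They satisfy $PE=B$, $P^2E=C$ and $H/B=P/R$. Put $D=q/C$ and
$$
v_1=Ca,\qquad w_3=Cb,\qquad v_2=Br,\qquad w_2=Bs,\qquad g=(a,b).
$$
Thus $1\le|a|,|b|\le cD$. Let $\lambda$ be the class of $v_3$ modulo $R$. The equation in \eqref{cong} becomes $aw_1+bv_3+Ers=0$, and \eqref{cong} implies
\begin{equation}\label{rs}
\alpha r+\xi^2\lambda^2s\equiv0\md{P/R},\qquad a\overline\lambda+b\lambda+Ers\equiv0\md{gR}.
\end{equation}
These conditions depend only on $r$ modulo $P|a|$ and $s$ modulo $P|b|$. Let $\mathcal R=\mathcal R(a,b,\xi,\lambda)$ be the set of pairs of classes that satisfy them.

Fix $a,b,\lambda$, the integers $r,s$, and $x,y$. The possible pairs $(v_3,w_1)$ differ by multiples of $(Ra/g,-Rb/g)$. We apply \eqref{tile} to the condition $|Z|\le c$ if $|a|\ge|b|$, and to $|Z'|\le c$ otherwise. The sum over $(v_3,w_1)$ of the measure of the admissible $z$ is then
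$$
\ll\frac g{R\max(|a|,|b|)}.
$$
Since $v_1Z'+XY+Zw_3=0$, the pair $(X,Y)$ lies in the region
$$
|X|\le cM,\qquad|Y|\le cq/M,\qquad|XY|\le2cC\max(|a|,|b|),
$$
which has area $O(q^\eps C\max(|a|,|b|))$. We split $r$ and $s$ into classes modulo $P|a|$ and $P|b|$, and unfold the integrals over $x$ and $y$ to $\R$. We then take $X$ and $Y$ as variables, so that $dx\,dy=dX\,dY/(C^2|ab|)$. This gives
\begin{equation}\label{T1a}
\mathscr T_1\ll\frac{q^\eps}{CR}\sum_{a,b}\frac g{|ab|}\sum_{\xi,\lambda}\ \sup_{x,y}\sum_{(r,s)\in\mathcal R}F_\xi\Big(x-\frac r{Pa},y+\frac s{Pb}\Big).
\end{equation}

Let $a',b',g'$ be the largest divisors of $a,b,g$ that are coprime to $q$. If $(r,s)\in\mathcal R$ then $g'\mid rs$. So $\mathcal R$ is the union, over the factorizations $g'=g_1g_2$, of the sets
$$
\{(r,s)\in\mathcal R:g_1\mid r,\ g_2\mid s\}.
$$
Put $n_1=a'/g_1$ and $n_2=b'/g_2$. Each of these sets is stable under $r\mapsto r+P|a|/n_1$. Indeed, this shift is a multiple of $Pg_1$, and it changes $Ers$ by $B(|a|/a')g_1s$, which is a multiple of $gR$. Likewise each set is stable under $s\mapsto s+P|b|/n_2$. So each set is a disjoint union of grids to which \eqref{grid} applies. As $F_\xi\ge0$, we deduce from \eqref{T1a} that $\mathscr T_1\ll q^\eps(\mathscr T_1'+\mathscr T_1'')$, where
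\begin{align*}
\mathscr T_1'&=\frac M{CR^2}\sum_{\xi,\lambda}\sum_{a,b}\frac{g|\mathcal R|}{|ab|},\\
\mathscr T_1''&=\frac1{CR}\sum_{\xi,\lambda}\sum_{a,b}\frac{g|\mathcal R|}{|ab|}\sum_{g_1g_2=g'}\mathscr E_\xi\Big(\frac{a'}{g_1},\frac{b'}{g_2}\Big).
\end{align*}
Note that $|\mathcal R|/(P^2|ab|)$ is the measure of the set of $(r,s)\in\Zh^2$ satisfying \eqref{rs}.

\smallskip
\emph{The sum $\mathscr T_1'$.} Fix $\xi$, $\lambda$ and $g$. The second congruence in \eqref{rs} forces $g\mid Ers$. Hence $h_1\mid r$ and $h_2\mid s$ for some factorization $h_1h_2=g/(g,E)$. Given $r$, the first congruence then leaves at most one class of $s$ modulo $\mathrm{lcm}(h_2,P/R)$. Moreover $(g,E)(h_2,P/R)\le(g,EP)=(g,B)$. So the relevant pairs $(r,s)$ lie in a set, independent of $a$ and $b$, of measure at most
$$
\tau(g)\,\frac{(g,B)}g\cdot\frac RP.
$$
For each such pair, the second congruence determines $a/g$ modulo $R$ in terms of $b/g$. This leaves $O((D/g)(1+D/R))$ choices for $(a,b)$. Since $\sum_{g\le cq}\tau(g)(g,B)/g\ll q^\eps$, we find that
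\begin{equation}\label{T1b}
\mathscr T_1'\ll q^\eps\frac M{CR^2}\cdot R^2\cdot P^2\cdot\frac RP\cdot D\Big(1+\frac DR\Big)=q^\eps M\Big(\frac{qR}{BC}+\frac{q^2}{BC^2}\Big).
\end{equation}

\smallskip
\emph{The sum $\mathscr T_1''$.} Here we keep only the second congruence in \eqref{rs}. For given $r$ it has at most $(Er,gR)\le E\,(r,gR)$ solutions $s$ modulo $gR$. Therefore
$$
\frac{g|\mathcal R|}{|ab|}\le gP^2\,\frac{E\tau(gR)}{gR}\ll q^\eps\frac CR.
$$
We sum trivially over $\lambda$ and use \eqref{E} for the sum over $\xi$. This gives
\begin{equation}\label{T1c}
\mathscr T_1''\ll q^\eps\frac{MQ}{R^3}\sum_{a,b}\frac{(a',b')}{a'b'}\ll q^\eps\frac{MQ}{R^3}.
\end{equation}
In the last step we used that only $O(q^\eps)$ integers up to $cq$ have all their prime factors dividing $q$.

\subsection{The pairs with $v_1w_3=0$}

Recall that $v_3$ and $w_1$ are coprime to $q$. There are three cases.

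\smallskip
(i) Let $v_1=0$ and $w_3\ne0$. As $v$ is primitive, $(w_2,w_3)=l(-v_3,v_2)$ for an integer $l$. Both $l$ and $v_2$ are nonzero multiples of $B$, and \eqref{size} gives
$$
|l|\le cq,\qquad|v_2|\le cM,\qquad|v_2y+v_3|\le\frac{cq}{M|l|}.
$$
By \eqref{tile}, summing over $w_1\equiv\overline{v_3}\md R$ and integrating over $z$ produces a factor $O(1/R)$. No condition on $x$ remains, so the integral over $x$ can be bounded by \eqref{xmean}. By \eqref{tile} again, the sum over $v_3$ and the integral over $y$ produce $O(q/(M|l|))$. The contribution of this case is
$$
\ll q^\eps M\cdot\frac1R\cdot\frac MB\cdot\frac q{MB}=q^\eps\frac{Mq}{RB^2}.
$$

(ii) Let $w_3=0$ and $v_1\ne0$. Now $(v_1,v_2)=l(-w_2,w_1)$, where $l$ and $w_2$ are nonzero multiples of $B$ and
$$
|l|\le cq,\qquad|w_2|\le cq/M,\qquad|w_1-w_2x|\le cM/|l|.
$$
We sum over $v_3$ and integrate over $z$, which gives $O(1/R)$. We then integrate over $y$ using \eqref{ymean}. Finally we sum over $w_1$ and integrate over $x$, which gives $O(M/|l|)$. The contribution is again $O(q^\eps Mq/(RB^2))$.

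\smallskip
(iii) Let $v_1=w_3=0$. Then $v_2w_2=0$, so the last congruence in \eqref{cong} shows that $H$ divides both $v_2$ and $w_2$.

If $w_2=0$, then $w_1=\pm1$, and for each $u$ there are $O(1+M/H)=O(q^\eps)$ choices of $v$. By \eqref{ymean} these pairs contribute $O(q^\eps M)$.

If $w_2\ne0$, then $v=(0,0,\pm1)$ and $w_1\equiv\pm1\md R$. We integrate over $y$ using \eqref{ymean}. The sum over $w_1$ and the integral over $x$ give $O(1/R)$, and there are $O(q/(MH))$ choices of $w_2$. These pairs contribute $O(q/C)$, which is $O(M)$ by \eqref{range}.

\smallskip
Since $C\le BR^2$ by \eqref{div}, the three cases together give
\begin{equation}\label{T0}
\mathscr T_0\ll q^\eps M\Big(1+\frac{qR}{BC}\Big).
\end{equation}

\subsection{Conclusion}

Inserting \eqref{T1b}, \eqref{T1c} and \eqref{T0} into \eqref{IT}, we arrive at
$$
q^3|\mathscr I|^2\ll q^{1+\eps}M\Big(BC+\frac{q^2}C+qR+\frac{BCQ}{R^3}\Big).
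$$
As $qM=N$, Proposition \ref{prop} now follows from Lemma \ref{period}. \qed

\section{Proof of Lemma 1}

For $\phi\in\pi^\infty$ let $W_\phi(g)=\int_{[U]}\phi(ug)e(-x-y)\,du$, and for integers $l,d$ let
$$
\phi_{l,d}(g)=\int_0^1\!\!\int_0^1\phi(u(0,y,z)g)e(-lz-dy)\,dy\,dz.
$$
The Fourier--Whittaker expansion of a Hecke cusp form \cite[Chapter 6]{Go}, \cite{JPSS} gives
\begin{equation}\label{FW}
\phi_{0,1}(g)=\sum_{n\ne0}\frac{A_\pi(1,|n|)}{|n|}W_\phi(\diag(n,1,1)g).
\end{equation}
In this section $2\times2$ matrices are embedded in the upper left corner of $GL_3$.

\subsection{Unfolding the period}

Let $(d,q)=1$ and choose $\gamma_d=\left(\begin{smallmatrix}\overline d&*\\q&d\end{smallmatrix}\right)\in SL_2(\Z)$. The $(2,3)$ entry of $\gamma_du(0,y,z)\gamma_d^{-1}$ is $qz+dy$. Hence $\phi_{q,d}(g)=\phi_{0,1}(\gamma_dg)$, and in particular $\phi_{q,d+q}(g)=\phi_{q,d}(u(1,0,0)g)$. Integrating first over $y$ and $z$, we obtain
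$$
\mathscr I(\phi,\Phi)=\sum_{\substack{d\md q\\(d,q)=1}}\chi(d)\int_\R\phi_{0,1}\big(\gamma_du(x,0,0)\mathbf a\big)\Phi\Big(\frac{d+qx}M\Big)dx.
$$
Substitute $x=(Ms-d)/q$, and put $\omega=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Matrix multiplication shows that
$$
\gamma_du(x,0,0)\mathbf a=u(\overline d/q,0,0)\diag(1/N,1,1)\,\omega\,u(s,0,0).
$$
Let $\phi^\Phi(g)=\int_\R\Phi(s)\phi(g\omega u(s,0,0))\,ds$. Since $\chi$ is primitive, we have $\sum_d\chi(d)e(n\overline d/q)=\chi(n)\tau_{\overline\chi}$ for every $n$, and the Gauss sum satisfies $|\tau_{\overline\chi}|=q^{1/2}$. So \eqref{FW} yields
\begin{equation}\label{unf}
\mathscr I(\phi,\Phi)=\frac{M\tau_{\overline\chi}}q\sum_{n\ne0}\frac{A_\pi(1,|n|)\chi(n)}{|n|}W_{\phi^\Phi}(\diag(n/N,1,1)).
\end{equation}

\subsection{Choosing the vectors}

Take $\phi_0\in\pi^\infty$ with $W_{\phi_0}(1)\ne0$. We require the support of $V$ to be so small that $W_{\phi_0}(\diag(y,1,1))$ does not vanish on it. There is then a Schwartz function $h$ with
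$$
W_{\phi_0}(\diag(y,1,1))\int_\R h(x)e(xy)\,dx=yV(y)\qquad(y\ne0).
$$
The vector $\phi^*(g)=\int h(x)\phi_0(gu(x,0,0))\,dx$ lies in $\pi^\infty$ and satisfies $W_{\phi^*}(\diag(y,1,1))=yV(y)$.

The theorem of Dixmier and Malliavin \cite{DM} concerns a continuous representation $\rho$ of a Lie group on a Fr\'echet space. It states that every smooth vector is a finite sum of vectors $\rho(f)v$, where $f$ is smooth and compactly supported and $v$ is a smooth vector. We apply it to the group $\{u(s,0,0):s\in\R\}$ acting on $\pi^\infty$ and to the vector $g\mapsto\phi^*(g\omega^{-1})$. This gives a finite decomposition $\phi^*=\sum_i\phi_i^{\Phi_i}$. By \eqref{unf},
$$
\sum_i\mathscr I(\phi_i,\Phi_i)=\frac{M\tau_{\overline\chi}}{qN}\mathscr S(N)=\frac{\tau_{\overline\chi}}{q^2}\mathscr S(N).
$$
A second application of the theorem, now to $SL_3(\R)$, splits each $\phi_i$ into finitely many vectors of the required form. \qed

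\section{Proof of Lemma 2}

\subsection{Invariance and volume}

Let $p\mid q$. The relations $H\mid BR$ and $C\mid B^2$ show that the compact set $\mathcal B_p$ is closed under multiplication, so it is a group. We claim that for $\beta\in\mathcal B_p$ and $n\in\Lambda_p$,
\begin{equation}\label{swap}
\beta n=n'\beta'\quad\text{with }n'\in\Lambda_p,\ \beta'\in\mathcal B_p\text{ and }\psi_1(n')=\psi_1(n).
\end{equation}
For diagonal $\beta$ this holds with $\beta'=\beta$, because the diagonal entries are congruent modulo $R$. So we may suppose that $\beta$ is unipotent. For $n=u(x,y,z)$ we then have
$$
\beta n=\begin{pmatrix}1&x&z\\\beta_{21}&1+\beta_{21}x&y+\beta_{21}z\\\beta_{31}&\beta_{32}+\beta_{31}x&1+\beta_{32}y+\beta_{31}z\end{pmatrix}.
$$
The lower right minors of sizes one and two are
$$
\Delta_1=1+\beta_{32}y+\beta_{31}z,\qquad\Delta_2=1+\beta_{21}x+(\beta_{21}\beta_{32}-\beta_{31})(xy-z).
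$$
Both lie in $1+R\Z_p$ by \eqref{div} and \eqref{Bp}. They are units, since $p\mid R$. Hence $\beta n=u(x',y',z')\beta'$, where
$$
x'=\frac{x+\beta_{32}(xy-z)}{\Delta_2},\qquad y'=\frac{y+\beta_{21}z}{\Delta_1},\qquad z'=\frac z{\Delta_1},
$$
$$
\beta'=\begin{pmatrix}1/\Delta_2&0&0\\\beta_{21}-\beta_{31}y'&\Delta_2/\Delta_1&0\\\beta_{31}&\beta_{32}+\beta_{31}x&\Delta_1\end{pmatrix}.
$$
Here $\beta_{32}xy\in\Z_p$, while $\beta_{21}z$ and $\beta_{32}z$ lie in $R^{-1}\Z_p$. So $u(x',y',z')\in\Lambda_p$, and modulo $\Z_p$ we have
$$
\alpha x'+y'\equiv\alpha x+y+(\beta_{21}-\alpha\beta_{32})z\equiv\alpha x+y.
$$
Also $\beta_{31}x$ and $\beta_{31}y'$ lie in $H\Z_p$, so $\beta'\in\mathcal B_p$. This proves \eqref{swap}.

It follows that $\Lambda_p\mathcal B_p$ is a group. It also follows that left multiplication by $\beta$ permutes the finitely many cosets $nGL_3(\Z_p)$, $n\in\Lambda_p$, and preserves the value of $\psi_1$ on them. Therefore $\phi^\flat(g\beta)=\phi^\flat(g)$. Clearly $\phi^\flat(gn)=\overline{\psi_1(n)}\phi^\flat(g)$ for $n\in\Lambda_p$, and $\phi^\flat$ is right invariant under $GL_3(\Z_\ell)$ for primes $\ell\nmid q$. Thus $|\phi^\flat|$ is right $J$-invariant.

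On the open cell, the Haar measure of $GL_3(\Q_p)$ is the product of a Haar measure on $U(\Q_p)$ and a right Haar measure on the lower triangular group. Normalize these two measures so that the groups of integral points have volume $1$. The product of those two groups has volume $p^3/((p+1)(p^2+p+1))\ge1/3$ in $GL_3(\Z_p)$. The group $\prod_{p\mid q}\Lambda_p$ has volume $R^2H$. By \eqref{Bp}, the group $\prod_{p\mid q}\mathcal B_p$ has volume at least $(R^2BHC)^{-1}$. Hence $J$ is open and $\vol(J)\gg q^{-\eps}(BC)^{-1}$.

\subsection{The norm}

All integrals below are taken with respect to probability measures. For $l,d$ modulo $H$ let
$$
\phi^{(l,d)}(g)=\int_{H^{-1}\Zh}\int_{H^{-1}\Zh}\phi(gu(0,y,z))e(lz+dy)\,dy\,dz,
$$
where $e$ is evaluated through $H^{-1}\Zh/\Zh\cong H^{-1}\Z/\Z$. These functions are pairwise orthogonal, and their sum is $\phi$. The group $GL_2(\Zh)$ in the upper left corner fixes $\phi$. It permutes transitively the components with $(l,d,H)=1$, of which there are $\gg H^2$. So each of these has squared norm $O(H^{-2}\|\phi\|^2)$. Since $H$ and $R$ have the same prime factors, the vector
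$$
\varphi=\sum_{\substack{d\md H\\d\equiv1\md R}}\phi^{(0,d)}
$$
satisfies $\|\varphi\|^2\ll(HR)^{-1}\|\phi\|^2$.

The vector $\varphi$ is the average of $\phi(gu(0,y,z))e(y)$ over $y\in R^{-1}\Zh$ and $z\in H^{-1}\Zh$. It is fixed by $u(x,0,0)$ for $x\in\Zh$ and by $\diag(t,1,1)$ for $t\in\Zh^\times$. It is therefore the orthogonal sum of the vectors
$$
\varphi^{(j)}(g)=\int_{R^{-1}\Zh}\varphi(gu(x,0,0))e(jx)\,dx,\qquad j\md R,
$$
and those with $(j,R)=1$ all have the same norm. There are $\gg R^{1-\eps}$ of them, and $\phi^\flat=\varphi^{(\alpha)}$ is one. This gives the bound for $\|\phi^\flat\|$. \qed

\section{Character sums}

We now prove Lemma \ref{charsum}. Let $R\mid m$, and replace $d$ by $d+q/R$ in $\mathfrak C_\xi(m,n)$. Both $\chi(d+m)$ and $\chi(d)$ are multiplied by $e(\alpha\overline\xi/R)$. Hence $\mathfrak C_\xi(m,n)=e(n/R)\mathfrak C_\xi(m,n)$, which proves the first assertion.

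For the second assertion, the Chinese remainder theorem reduces us to proving the bound with an absolute constant when $q=p^\kappa$. Write $R=p^\nu$ and $(m,q)=p^\mu$, so that $\mu\ge\nu\ge1$, and put
$$
j=\max\big(\nu,\lceil(\kappa-\mu)/2\rceil\big).
$$
We have $3\nu\le\kappa$ and $Q=p^{\lceil(\kappa+\nu)/2\rceil}$. It follows that $p^{\nu+j}\le Q$, and so $p^{\mu+j}\le Q\,(m/R,q)$. It is therefore enough to show that
\begin{equation}\label{local}
\sum_\xi|\mathfrak C_\xi(m,n)|\ll p^{\mu+j}.
\end{equation}
This is trivial if $\mu+j\ge\kappa$. It is also trivial if $p^\mu=2$, since then $\nu=1$ and $q\le2^7$. We exclude these two cases.

Since $2(\mu+j)\ge\kappa$ and $\chi$ is primitive, there is an integer $\eta$ coprime to $p$ such that $\chi(1+t)=e(\eta t/q)$ whenever $p^{\mu+j}\mid t$. Let $p\nmid d$ and $p^j\mid h$. As $\mu+2j\ge\kappa$, we have
$$
\frac{d+h+m}{d+h}\cdot\frac d{d+m}=1-\frac{mh}{(d+h)(d+m)}\equiv1-\frac{mh}{d(d+m)}\md q.
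$$
The shift $d\mapsto d+h$ preserves the class of $d$ modulo $R$, and it multiplies the summand of $\mathfrak C_\xi(m,n)$ by
$$
e\Big(\frac{h\big(n-\eta m\,\overline{d(d+m)}\big)}q\Big).
$$
Averaging over $h$, we see that the sum may be restricted to those $d$ with
$$
\eta m\,\overline{d(d+m)}\equiv n\md{p^{\kappa-j}}.
$$
This congruence determines $d(d+m)$ modulo $p^{\kappa-j-\mu}$, and hence also $(d+m/2)^2$ to the same modulus. The number $d+m/2$ is a $p$-adic unit, because $p\mid m$ when $p$ is odd and $4\mid m$ when $p=2$. So $d$ lies in at most four classes modulo $p^{\kappa-j-\mu}$. At most $4p^{\mu+j}$ classes $d$ modulo $q$ survive, for all $\xi$ together. This proves \eqref{local}, and completes the proofs of Lemma \ref{charsum} and Theorem \ref{main}. \qed

\begin{thebibliography}{99}

\bibitem{Ag} K. Aggarwal, \emph{A new subconvex bound for $GL(3)$ $L$-functions in the $t$-aspect}, Int. J. Number Theory 17 (2021).

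\bibitem{ALM} K. Aggarwal, W. H. Leung and R. Munshi, \emph{Short second moment bound and subconvexity for $GL(3)$ $L$-functions}, arXiv:2206.06517.

\bibitem{Ba} E. M. Baruch, \emph{Local factors attached to representations of $p$-adic groups and strong multiplicity one}, Ph.D. thesis, Yale University, 1995.

\bibitem{BM} V. Blomer and D. Mili\'cevi\'c, \emph{$p$-adic analytic twists and strong subconvexity}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).

\bibitem{DM} J. Dixmier and P. Malliavin, \emph{Factorisations de fonctions et de vecteurs ind\'efiniment diff\'erentiables}, Bull. Sci. Math. 102 (1978).

\bibitem{Go} D. Goldfeld, \emph{Automorphic forms and $L$-functions for the group $GL(n,\R)$}, Cambridge University Press, 2006.

\bibitem{HB} D. R. Heath-Brown, \emph{Hybrid bounds for Dirichlet $L$-functions}, Invent. Math. 47 (1978).

\bibitem{HoN} R. Holowinsky and P. D. Nelson, \emph{Subconvex bounds on $GL_3$ via degeneration to frequency zero}, Math. Ann. 372 (2018).

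\bibitem{HuN} Y. Hu and P. D. Nelson, \emph{The subconvexity bound for standard $L$-function in level aspect}, arXiv:2503.12310.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, American Mathematical Society, 2004.

\bibitem{JPSS} H. Jacquet, I. I. Piatetski-Shapiro and J. Shalika, \emph{Automorphic forms on $GL(3)$, I and II}, Ann. of Math. 109 (1979).

\bibitem{LM} Y. Lin and Ph. Michel, \emph{On algebraic twists with composite moduli, II}, arXiv:2605.06363.

\bibitem{Ma} S. Marshall, \emph{Subconvexity for $L$-functions on $U(n)\times U(n+1)$ in the depth aspect}, arXiv:2309.16667.

\bibitem{MuS} R. Munshi, \emph{Bounds for twisted symmetric square $L$-functions III}, Adv. Math. 235 (2013).

\bibitem{MuII} R. Munshi, \emph{The circle method and bounds for $L$-functions, II: Subconvexity for twists of $GL(3)$ $L$-functions}, Amer. J. Math. 137 (2015).

\bibitem{MuIII} R. Munshi, \emph{The circle method and bounds for $L$-functions, III: $t$-aspect subconvexity for $GL(3)$ $L$-functions}, J. Amer. Math. Soc. 28 (2015).

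\bibitem{MuIV} R. Munshi, \emph{The circle method and bounds for $L$-functions, IV: Subconvexity for twists of $GL(3)$ $L$-functions}, Ann. of Math. 182 (2015).

\bibitem{Ne} P. D. Nelson, \emph{Bounds for standard $L$-functions}, arXiv:2109.15230.

\bibitem{SZ} Q. Sun and R. Zhao, \emph{Bounds for $GL_3$ $L$-functions in depth aspect}, Forum Math. 31 (2019); arXiv:1803.10973.

\bibitem{Ve} A. Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. 172 (2010).

\bibitem{WZ} X. Wang and T. Zhu, \emph{Hybrid subconvexity bounds for twists of $GL(3)$ $L$-functions}, arXiv:2112.15378.

\end{thebibliography}

\end{document}
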